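\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\im}{Im}

\let\emph\relax
\DeclareTextFontCommand{\emph}{\bfseries\em}

\begin{document}
\title[A rank formula for degeneracy loci]{A rank formula for the Schur coefficients of degeneracy loci}
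\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Schubert coefficients of many orbit closures in Grassmannians can be read from one tangent space: they are the ranks of the components of its Pl\"ucker vector. This gives a closed formula for the Schur expansion of every degeneracy locus of a quiver of type A, D, or E, with any orientation, and it shows that these quiver polynomials are characters. In type A we also give a tableau formula. There are further applications to torus orbit closures and to diagram varieties.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

It has been known since Giambelli that the class of a determinantal locus is a Schur polynomial, and so is the character of a representation. For the loci of Kempf and Laksov, and their vexillary generalizations, Anderson and Fulton \cite{AF} expanded the class in Schur determinants and found formulas for the coefficients. These loci come from a chain of maps of vector bundles. Here we find the Schur coefficients when the chain is replaced by any quiver with finitely many types of degeneracy, that is, any quiver of type A, D, or E.

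Some notation is needed to state the formula. We work over $\C$. Write $\bS_\lambda$ for the Schur functor of a partition $\lambda$, and $s_\lambda$ for its character; on a virtual bundle, $s_\lambda=\Det(c_{\lambda'_i+j-i})$, with $\lambda'$ the conjugate partition. For a sequence $\lambda=(\lambda(1),\ldots,\lambda(n))$ of partitions, and sequences $A=(A_1,\ldots,A_n)$ and $B=(B_1,\ldots,B_n)$ of vector spaces or bundles, set
\[
\bS_\lambda A=\bigotimes \bS_{\lambda(i)}A_i,\qquad s_\lambda(A)=\prod s_{\lambda(i)}(A_i),
\]
and $\Hom(A,B)=\bigoplus\Hom(A_i,B_i)$. The Cauchy decomposition is
\begin{equation}\label{cauchy}
\ext^m\Hom(A,B)=\bigoplus_{|\lambda|=m}\Hom(\bS_\lambda A,\bS_{\lambda'}B).
\end{equation}

Let $Q$ be a Dynkin quiver with vertices $1,\ldots,n$, and let $R$ be a representation of $Q$. Given bundles $E_i$ of ranks $\dim R_i$, with maps along the arrows, there is a locus $\Omega$ where the fiber lies in the closure of the orbit of $R$. Its expected codimension is $d=\dim\Ext^1(R,R)$. Following Buch \cite{Bu}, its class is written
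\begin{equation}\label{qc}
[\Omega]=\sum_{|\mu|=d}c_\mu(R)\,\prod_{i=1}^n s_{\mu(i)}\Bigl(E_i-\bigoplus_{j\to i}E_j\Bigr),
\end{equation}
where $\mu(i)$ has at most $\dim R_i$ parts. The integers $c_\mu(R)$ are the \emph{quiver coefficients}. Let $P(i)$ be the indecomposable projective at $i$, so $R_i=\Hom_Q(P(i),R)$, and set $W_i=\Ext^1(R,P(i))$. Composition gives a map $\bigoplus W_i\otimes R_i\to\Ext^1(R,R)$. By \eqref{cauchy}, its $d^{\text{th}}$ exterior power is a collection of bilinear forms
\[
B_\mu\colon \bS_{\mu'}W\times\bS_\mu R\longrightarrow \ext^d\Ext^1(R,R)\cong\C .
\]
In \S2 we prove that
\[
c_\mu(R)\,=\,\rank B_\mu .
\]

For an equioriented chain, the coefficients were introduced by Buch and Fulton \cite{BF}, and Knutson, Miller, and Shimozono \cite{KMS} found positive formulas for them. For other Dynkin quivers, Buch \cite{Bu} gave an algorithm and Rim\'anyi \cite{Ri} an iterated residue, both involving cancellation. Buch also gave positive formulas in type A$_3$.

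The formula comes from a general theorem, proved in \S1. Suppose the group of units of an associative algebra acts on a product of Grassmannians, and $Y$ is an orbit closure containing finitely many orbits. The Pl\"ucker vector of a tangent space to the open orbit lies in a space of the form \eqref{cauchy}, so its components are linear maps. The theorem says that their ranks are the Schubert coefficients of $Y$.

The closest earlier work is that of Belkale \cite{Be}, who constructed a basis of invariants from the points of an intersection of Schubert varieties, and its extension to quivers by Derksen, Schofield, and Weyman \cite{DSW}. We use Belkale's argument for one inequality. In those papers the reverse inequality comes from computing both sides as Littlewood-Richardson numbers. No such computation is available here, and we use an interpolation identity instead. Classes have also been identified with characters by Kra\'skiewicz and Pragacz \cite{KP} for Schubert polynomials (cf.~\cite{Wa}), and by Pawlowski \cite{P2} for positroid varieties. That the components of tangent Pl\"ucker vectors detect the \textit{vanishing} of Schubert coefficients is well known, cf.~\cite{Br}.

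In \S3 we count the coefficients by tableaux, for type A quivers of any orientation. An analogue of the tableau formula of \cite{KMS} for these quivers was left open in \cite{KKR}. We do not have a counting rule in types D and E. The last section applies the theorem of \S1 to other orbit closures.

\section{A Rank Formula for Orbit Closures}

\subsection{The formula}

Let $\cB$ be a finite-dimensional associative algebra with $1$, and let $H$ be its group of units. Fix finite-dimensional left $\cB$-modules $M_1,\ldots,M_n$, and linear subspaces $S_i\subset M_i$. So $S$ is a point of $\prod\Gr(\dim S_i,M_i)$; let $\cS=(\cS_1,\ldots,\cS_n)$ be the tautological subbundles on this product. Let $Y$ be the closure of the orbit $HS$, and $m$ its dimension. For $|\lambda|=m$, set
\[
\delta_\lambda=\int_Y s_\lambda(\cS^*).
\]
These are the coefficients of $[Y]$ in the Schubert basis.

The tangent space $T$ to the orbit at $S$ is the image of $\cB$ in $\Hom(S,M/S)$. Its \emph{Pl\"ucker vector} is a generator $\xi$ of $\ext^mT$. By \eqref{cauchy} it has components
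\[
\xi_\lambda\colon\bS_\lambda S\longrightarrow\bS_{\lambda'}(M/S).
\]

\begin{thm}\label{main}
For every $\lambda$ with $|\lambda|=m$, one has $\delta_\lambda\leq\rank\xi_\lambda$. If each component of $Y\smallsetminus HS$ of dimension $m-1$ contains a dense orbit, then
\[
\delta_\lambda=\rank\xi_\lambda .
\]
In particular, equality holds whenever $Y$ has finitely many orbits.
\end{thm}

We begin with two facts from linear algebra. For $\xi$ in $\ext^m\Hom(A,B)$, and maps $f\in\Hom(A',A)$ and $g\in\Hom(B,B')$, write $g\xi f$ for the image of $\xi$ under the $m^{\text{th}}$ exterior power of $\phi\mapsto g\phi f$. Its components are $\bS_{\lambda'}(g)\circ\xi_\lambda\circ\bS_\lambda(f)$.

\begin{lem}\label{span}
For $\xi$ in $\ext^m\Hom(A,B)$, and any sequence $C$ of vector spaces, the span of the $\xi\beta$, for $\beta\in\Hom(C,A)$, is $\bigoplus_\lambda\Hom(\bS_\lambda C,\im\xi_\lambda)$.
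\end{lem}

\begin{proof}
The space $\Sym^m\Hom(C,A)=\bigoplus_\lambda\Hom(\bS_\lambda C,\bS_\lambda A)$ is spanned by the powers $\beta^m=(\bS_\lambda(\beta))_\lambda$.
\end{proof}

When each $\mu(i)$ lies in a specified rectangle, $\hat\mu$ denotes the sequence of complementary partitions.

\begin{lem}\label{dual}
Let $q$ be a surjection from $\Hom(A,B)$ to a space of dimension $d$, and $\xi$ the Pl\"ucker vector of its kernel. Let $|\mu|=d$, with $\mu(i)$ in the rectangle with $\dim B_i$ rows and $\dim A_i$ columns, and set $\lambda=\hat\mu'$. The standard isomorphism $\bS_{\hat\mu}B\cong(\bS_\mu B)^*$ takes $\im\xi_\lambda$ to the image of the map $\bS_{\mu'}A^*\to(\bS_\mu B)^*$ defined by $\ext^dq$.
\end{lem}

\begin{proof}
Wedging with $\xi$ is a linear form on $\ext^d\Hom(A,B)$, and it is a nonzero multiple of $\ext^dq$. By Schur's lemma, the wedge product pairs the summand $\bS_{\mu'}A^*\otimes\bS_\mu B$ only with the summand $\bS_\lambda A^*\otimes\bS_{\hat\mu}B$, and it does so by the tensor product of the standard pairings of the factors.
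\end{proof}

The theorem depends on being able to vary the source and target of a tangent vector separately. For points $z=gS$ and $y=hS$ of the orbit, let $T(z,y)$ be the image of $\cB$ in $\Hom(z,M/y)$. Associativity and the unit of $\cB$ give:
\begin{enumerate}
\item[(a)] $T(z,y)=hTg^{-1}$, because $h\cB g^{-1}=\cB$. So $\ext^mT(z,y)$ is spanned by $h\xi g^{-1}$.
\item[(b)] $T(z,y)$ contains the composite $\iota\colon z\hookrightarrow M\to M/y$, which is nonzero when $z\neq y$.
\end{enumerate}

\subsection{The inequality}

This part follows the method of \cite{Be}. We may assume each $\lambda(i)$ fits in the rectangle for its Grassmannian, since otherwise both sides vanish. Choose a general complete flag in each $M_i$, and let $\Sigma$ be the corresponding product of Schubert cells, whose closure has class $s_\lambda(\cS^*)$. By Kleiman's theorem, $\overline{\Sigma}$ meets $Y$ transversally in $\delta_\lambda$ points $y_a=h_aS$, all of them in $\Sigma\cap HS$.

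For $z$ and $y$ in $\Sigma$, let $\Sigma(z,y)$ be the space of $\phi$ in $\Hom(z,M/y)$ with
\[
\phi(z_i\cap L)\subset(L+y_i)/y_i
\]
for each $i$ and each member $L$ of the flag in $M_i$. It contains $\iota$, and $\Sigma(y,y)$ is the tangent space to $\Sigma$ at $y$. In bases of $z_i$ and $M_i/y_i$ adapted to the induced flags, $\Sigma(z,y)$ is defined by the vanishing of the matrix entries in Young diagrams of shapes $\lambda(i)$. The wedge product of these $m$ linear forms is a highest weight vector. It therefore has the form $v_z\otimes w_y$, where $v_z\in\bS_\lambda z$ depends only on $z$, and $w_y\in(\bS_{\lambda'}(M/y))^*$ only on $y$.

By (a), the number
\[
\theta_{ab}=\bigl\langle w_{y_a},\;h_a\,\xi_\lambda\,h_b^{-1}\,v_{y_b}\bigr\rangle
\]
is nonzero exactly when $T(y_b,y_a)\cap\Sigma(y_b,y_a)=0$. This holds for $a=b$, by transversality, and it fails for $a\neq b$, by (b). So $(\theta_{ab})$ is an invertible diagonal matrix of size $\delta_\lambda$. Since it factors through $\xi_\lambda$, we have $\delta_\lambda\leq\rank\xi_\lambda$.

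\subsection{An interpolation identity}

Assume now that each boundary divisor contains a dense orbit. We will prove all the equalities together, by bounding a weighted sum of the ranks.

Choose spaces $C_i$ with $\dim C_i=\dim S_i$, and set $V=\Hom(C,M)$. Let $\tilde Y$ be the normalization of $Y$, and let $\bE$ be the total space of the bundle on $\tilde Y$ with fibers $\bE_y=\Hom(C,y)\subset V$. The projection $\bE\to V$ is proper. It is birational onto its image, a cone, because a general $\alpha\in\bE_y$ has image $y$. Choose a linear surjection $p\colon V\to V'$, with $\dim V'=\dim\bE$, whose kernel meets this cone only in $0$. Then $p$ is injective on every $\bE_y$, and the composite
\[
\pi\colon\bE\longrightarrow V'
\]
is proper and generically finite. The fiber over $v$ is the zero locus of $v$, regarded as a section of the rank $m$ bundle on $\tilde Y$ with fibers $V'/p\bE_y$. By Cauchy's formula,
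\[
\deg\pi=\int_{\tilde Y}c_m(-\Hom(C,\cS))=\sum_\lambda\delta_\lambda\,\dim\bS_\lambda C .
\]
By Lemma~\ref{span}, the vectors $\xi\gamma$, for $\gamma\in\bE_S$, span a space of dimension $\sum_\lambda\rank\xi_\lambda\cdot\dim\bS_\lambda C$. If $\bS_\lambda C=0$, then $\xi_\lambda$ and $\delta_\lambda$ both vanish. So the theorem will follow if this span has dimension at most $\deg\pi$.

Let $\ell_y\colon\ext^m(V/\bE_y)\to\ext^m(V'/p\bE_y)$ be the map induced by $p$. Its target is a line, so the ratio of two values is a number. Write a point of $\bE$ over the orbit as $\alpha=h\beta$, with $h\in H$ and $\beta\in\bE_S$, and put $y=hS$. For $\gamma\in\bE_S$, set
\[
F_\gamma(\alpha)=\frac{\ell_y(h\xi\gamma)}{\ell_y(h\xi\beta)}\;\xi\beta\;\in\;\ext^m(V/\bE_S).
\]
If $g\in H$ fixes $S$, then $g\xi$ and $\xi g^{-1}$ are multiples of $\xi$, by (a). So this expression is unchanged when $(h,\beta)$ is replaced by $(hg,g^{-1}\beta)$, and it depends only on $\alpha$.

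The denominator is the Jacobian of $\pi$. Indeed, let $y$ be any smooth point of $\tilde Y$, and $\alpha\in\bE_y$. The differential of $\pi$ maps $\bE_y$ isomorphically to $p\bE_y$, and on the quotient it takes a tangent vector $\phi$ of $\tilde Y$ to $p(\phi\alpha)$. Up to a unit, the Jacobian is therefore
\begin{equation}\label{jac}
J(\alpha)=\ell_y(\zeta\alpha),
\end{equation}
where $\zeta\in\ext^m\Hom(y,M/y)$ is the image of a local generator of $\ext^mT\tilde Y$. On the orbit, choosing $h$ locally as a holomorphic function of $y$, we can take $\zeta=h\xi h^{-1}$, and then $J=\ell_y(h\xi\beta)$. Thus $F_\gamma$ is a rational function on $\bE$, and $JF_\gamma$ has no pole over the orbit.

Call $v\in V'$ \textit{good} if all points of $\pi^{-1}(v)$ lie over the orbit and have $J\neq0$. The good points form a dense open set.

\begin{prop}\label{interp}
For every good $v$ and every $\gamma\in\bE_S$,
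\[
\xi\gamma=\sum_{\pi(\alpha)=v}F_\gamma(\alpha).
\]
\end{prop}

For fixed $v$, this writes every $\xi\gamma$ as a linear combination of the same $\deg\pi$ vectors $\xi\beta$, so it completes the proof of Theorem~\ref{main}. The hypothesis on the boundary is used only in the following lemma.

\begin{lem}\label{pole}
$JF_\gamma$ has no pole along any prime divisor of $\bE$.
\end{lem}

\begin{proof}
It remains to consider $\bE|_\Delta$, for $\Delta$ a prime divisor of $\tilde Y$ outside the orbit. Since $\tilde Y\to Y$ is finite and $H$ is connected, $\Delta$ has a dense $H$-orbit. Take a small holomorphic arc $\alpha(t)$ meeting $\bE|_\Delta$ transversally at a general point $\alpha(0)$. It suffices to show that $JF_\gamma$ is holomorphic along this arc. Let $y(t)$ be its image in $\tilde Y$. Choose $b_1,\ldots,b_{m-1}$ in $\cB$ whose vector fields span the tangent space to $\Delta$ at $y(0)$.

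The condition $bS\subset y(t)$ is linear in $b\in\cB$, with coefficients holomorphic in $t$, and it has invertible solutions for $t\neq0$. After shrinking the arc, we can therefore write $y(t)=h(t)S$ for $t\neq0$, with $h(t)$ and $h(t)^{-1}$ meromorphic at $0$. Choose integers $i$ and $j$ so that the sections
\[
t^i\,h(t)\xi\;\text{ of }\;\ext^m\Hom(S,M/y(t)),\qquad
u^j\,\xi h(u)^{-1}\;\text{ of }\;\ext^m\Hom(y(u),M/S)
\]
are holomorphic and nonzero at $0$. Then
\[
\eta(t,u)=t^iu^j\,h(t)\,\xi\,h(u)^{-1}
\]
is a section of $\ext^m\Hom(y(u),M/y(t))$ which is holomorphic and nonzero where $u\neq0$, and also where $t\neq0$; that is, everywhere except perhaps at the origin.

The section $\iota$ of $\Hom(y(u),M/y(t))$ vanishes for $u=t$. So $\iota/(u-t)$ is holomorphic, and its value for $u=t$ is the velocity of $y(t)$. Set
\[
\zeta(t,u)=b_1\wedge\cdots\wedge b_{m-1}\wedge\frac{\iota}{u-t},
\]
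a holomorphic section of $\ext^m\Hom(y(u),M/y(t))$. For $t$ and $u$ distinct and nonzero, it lies in $\ext^mT(y(u),y(t))$ by (b), and this line is spanned by $\eta$ by (a). Hence $\zeta=f\eta$, with $f(t,u)$ holomorphic away from the origin. By Hartogs' theorem, $f$ is holomorphic at the origin too.

By the choice of the $b$'s, $\zeta(t,t)$ is the image of a generator of $\ext^mT\tilde Y$. So \eqref{jac} gives $J=f(t,t)\,t^{i+j}\,\ell_{y(t)}(h\xi h^{-1}\alpha)$ along the arc, and
\[
JF_\gamma=f(t,t)\cdot\ell_{y(t)}\bigl(t^i\,h(t)\xi\,\gamma\bigr)\cdot\bigl(t^j\,\xi h(t)^{-1}\alpha(t)\bigr).
\]
All three factors are holomorphic at $t=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{interp}]
The sum is the trace of $F_\gamma$, a rational function of $v$. Since $\bE$ is irreducible, the proper map $\pi$ is finite over the generic point of each prime divisor of $V'$. The Jacobian generates the different there, so the lemma says that the coordinates of $F_\gamma$ lie in the inverse different. Their traces therefore have no pole, and the sum is a polynomial in $v$. It is homogeneous of degree $0$, because $F_\gamma$ is unchanged by scaling $\alpha$. So it does not depend on $v$.

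By continuity we may assume $\gamma$ is general. For general $g\in H$, the point $v=p(g\gamma)$ is then good, and we evaluate the sum there. The term with $\alpha=g\gamma$ is $\xi\gamma$. Set $z=gS$. Any other point $\alpha$ of the fiber lies over a point $y=hS$ different from $z$, since $p$ is injective on $\bE_z$. By (a) and (b), $h\xi g^{-1}$ is a wedge product with $\iota$ as one factor. So
\[
h\xi\gamma=(h\xi g^{-1})(g\gamma)
\]
has the class of $g\gamma$ in $V/\bE_y$ as one factor. But $p(g\gamma)=p(\alpha)$ lies in $p\bE_y$. Hence $\ell_y(h\xi\gamma)=0$, and all the other terms vanish.
\end{proof}

\section{Application to Degeneracy Loci}

\subsection{The formula for quiver coefficients}

Let $Q$ be a Dynkin quiver and $R$ a representation, with $e_i=\dim R_i$. We write $\Hom_Q$ for homomorphisms of representations. The universal case of the locus $\Omega$ is the closure of the orbit of $R$ in $\Rep=\bigoplus_{j\to i}\Hom(R_j,R_i)$, under the group $\prod GL(R_i)$. Equation \eqref{qc} is an identity in equivariant cohomology, and it determines the $c_\mu(R)$ uniquely \cite[\S3]{Bu}. Let $d$, $W$, and $B_\mu$ be as in the introduction.

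\begin{thm}\label{quiver}
For every $\mu$ with $|\mu|=d$ and $\ell(\mu(i))\leq e_i$,
\[
c_\mu(R)=\rank B_\mu .
\]
In particular, $c_\mu(R)=0$ unless each $\mu(i)$ has at most $\dim W_i$ columns.
\end{thm}

The $W_i$ form a representation $W$ of the opposite quiver, whose dual is the Auslander-Reiten translate $\tau R$, cf.~\cite{ARS}. Since $\Ext^1(R,-)$ is right exact, $\Ext^1(R,R)$ is the tensor product $W\otimes_QR$ over the path algebra. Its dual is the subspace $\Hom_Q(R,\tau R)$ of $\Hom(R,\tau R)$. So the $B_\mu$ are the components of $\phi_1\wedge\cdots\wedge\phi_d$, for a basis $\phi_1,\ldots,\phi_d$ of $\Hom_Q(R,\tau R)$. With Lemma~\ref{span}, this gives

\begin{cor}\label{char}
For any vector spaces $C_1,\ldots,C_n$, the polynomial $\sum c_\mu(R)\,s_\mu(C)$ is the character of the representation of $\prod GL(C_i)$ spanned by the vectors
\[
\phi_1(a)\wedge\cdots\wedge\phi_d(a)\in\ext^d\Bigl(\bigoplus(\tau R)_i\otimes C_i\Bigr),\qquad a\in\bigoplus R_i\otimes C_i .
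\]
\end{cor}

If $R$ has no projective summand, the construction of $W$ from $R$, applied to $W$, gives back $R$. The forms for $W$ are then the transposes of those for $R$.

\begin{cor}
If $R$ has no projective summand, then $c_\mu(R)=c_{\mu'}(W)$.
\end{cor}

In the language of \cite[\S3]{Bu}, the quiver coefficients of such an $R$ are the \textit{dual} quiver coefficients of $\tau R$.

Here are three examples. Write $A_i=E_i-\bigoplus_{j\to i}E_j$. For the quiver $1\to2$, and $R$ a map of rank $r$, $W_2$ is dual to the kernel, and $\Ext^1(R,R)$ is the space of maps from the kernel to the cokernel. The only nonzero $B_\mu$ has rank one, and belongs to the rectangle with $e_2-r$ rows and $e_1-r$ columns. This is the Giambelli-Thom-Porteous formula.

In type D$_4$, with arrows from $1$, $2$, $3$ to $4$, let $R$ consist of three distinct planes in $\C^3$ containing a common line. Here $d=1$, and $\phi_1$ is the identity map of a common summand of $R$ and $\tau R$, with dimension vector $(1,1,1,2)$. So $[\Omega]=s_1(A_1)+s_1(A_2)+s_1(A_3)+2s_1(A_4)$.

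For $1\to2\leftarrow3\to4$, let $I[a,b]$ be the indecomposable supported on the interval $[a,b]$, and take $R=I[1,4]\oplus I[2,2]\oplus I[3,3]$. Then $\tau R=I[2,2]\oplus I[1,4]$ and $d=3$; the $\phi$'s are two identity maps and the inclusion $I[2,2]\subset I[1,4]$. The vectors in Corollary~\ref{char} are $u\otimes(u\wedge w)$, for $u\in C_2$ and $w\in C_1\oplus\cdots\oplus C_4$. Therefore
\begin{equation}\label{example}
[\Omega]=s_{(2,1)}(A_2)+s_2(A_2)\bigl(s_1(A_1)+s_1(A_3)+s_1(A_4)\bigr).
\end{equation}

\subsection{Presentations}

For a sequence $K$ of vector spaces, set $P(K)=\bigoplus K_i\otimes P(i)$, so that $\Hom_Q(P(K),R')=\Hom(K,R')$ for any representation $R'$. A \emph{presentation} of $R$ is an exact sequence
\[
0\longrightarrow P(K)\overset{X}{\longrightarrow}P(N)\longrightarrow R\longrightarrow0 .
\]
Set $k_i=\dim K_i$ and $l_i=\dim N_i$. From $P(N)_i=N_i\oplus\bigoplus_{j\to i}P(N)_j$, and the same equation for $K$, we get $k_i=l_i+\sum_{j\to i}e_j-e_i$.

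Each element of $K_i^*$ defines a map $P(K)\to P(i)$, so the connecting homomorphism gives a map $K_i^*\to W_i$. By naturality, the connecting homomorphism for $R$ factors as
\begin{equation}\label{connect}
\Hom(K,R)=\bigoplus K_i^*\otimes R_i\longrightarrow\bigoplus W_i\otimes R_i\longrightarrow\Ext^1(R,R).
\end{equation}
Call the presentation \emph{large} if $k_i\geq d$ and $K_i^*\to W_i$ is surjective, for all $i$.

Large presentations exist. Starting from any $X$, choose $\psi\colon P(K)\to P(C)$, with $\dim C_i\geq d$, such that the maps $\gamma\psi$, for $\gamma\in C_i^*$, fill $\Hom_Q(P(K),P(i))$. The map $(a,c)\mapsto(Xa,\,c-\psi a)$ from $P(K\oplus C)$ to $P(N\oplus C)$ is again a presentation of $R$. It is large, because $\gamma$ and $\gamma\psi$ now have the same image in $W_i$.

Fix a presentation. Let $\cX$ be the variety of subrepresentations of $P(N)$ whose quotients have dimension vector $e$, with universal sequence $0\to\cS\to P(N)\to\cE\to0$. Taking the vertices in an order compatible with the arrows, a point of $\cX$ is a succession of choices of quotients
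\[
0\longrightarrow\cK_i\longrightarrow N_i\oplus\bigoplus_{j\to i}\cE_j\longrightarrow\cE_i\longrightarrow0 .
\]
So $\cX$ is a tower of Grassmann bundles, as in \cite{Re}, and $\cK_i$ has rank $k_i$. Let $Z\subset\cX$ be the closure of the locus where the quotient is isomorphic to $R$.

\begin{lem}\label{integral}
If each $\mu(i)$ lies in the rectangle with $e_i$ rows and $k_i$ columns, then $c_\mu(R)=\int_Zs_{\hat\mu}(\cE)$.
\end{lem}

\begin{proof}
The frame bundle of $\cE$ is an open subset of $\Rep\times\Hom(N,R)$, on which $Z$ is cut out by $\Omega\times\Hom(N,R)$. So \eqref{qc} pulls back to
\[
[Z]=\sum_\nu c_\nu(R)\,s_{\nu}(-\cK)=\sum_\nu c_\nu(R)\,s_{\nu'}(\cK^*),
\]
and terms with some $\nu(i)$ outside its rectangle vanish. Consider one step $\rho$ of the tower, with bundles $\cK_i$ and $\cE_i$. The diagonal in its fiber square is the zero locus of the map $\cK_i\to\cE_i$ from one factor to the other, so it has class $\sum_\sigma s_{\sigma'}(\cK_i^*)\otimes s_{\hat\sigma}(\cE_i)$. Hence any class $x$ equals $\sum_\sigma s_{\sigma'}(\cK_i^*)\,\rho_*(x\,s_{\hat\sigma}(\cE_i))$. The $s_{\sigma'}(\cK_i^*)$ form a basis over the cohomology of the base, so $\rho_*(s_{\nu(i)'}(\cK_i^*)\,s_{\hat\mu(i)}(\cE_i))$ is $1$ if $\nu(i)=\mu(i)$, and $0$ otherwise. Now push forward down the tower.
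\end{proof}

\subsection{Proof of the formula}

Take a large presentation, and let $S\subset P(N)$ be the image of $X$. We apply Theorem~\ref{main} to the algebra $\cB=\End_Q(P(N))$, with $M_i=P(N)_i$. By the uniqueness of projective covers, two points of $\cX$ are in the same orbit exactly when their quotients are isomorphic. So $Y=Z$, and there are finitely many orbits by Gabriel's theorem. Set $\lambda=\hat\mu'$, so that $s_\lambda(\cS^*)=s_{\hat\mu}(\cE)$. Theorem~\ref{main} and Lemma~\ref{integral} give
\[
c_\mu(R)=\rank\bigl(\xi_\lambda\colon\bS_\lambda S\to\bS_{\hat\mu}R\bigr).
\]
Here $\xi$ is the Pl\"ucker vector of the image $T$ of $\cB$ in $\Hom_Q(S,R)$. Since $P(N)$ is projective, $T$ is also the image of $\Hom_Q(P(N),R)$. It is therefore the kernel of the surjection $\Hom_Q(S,R)\to\Ext^1(R,R)$.

Each $\lambda(i)$ has at most $k_i$ parts, so $\bS_\lambda K\neq0$. By Lemma~\ref{span}, $\im\xi_\lambda$ is the sum of the images of the maps $(\xi\beta)_\lambda$, as $\beta$ varies in any dense open subset of $\Hom(K,S)$. Use the set of $\beta$ that extend to isomorphisms $P(K)\to S$. Each of these is a presentation of $R$, and $\xi\beta$ is the Pl\"ucker vector of the kernel of the corresponding map \eqref{connect}. By Lemma~\ref{dual}, the isomorphism $\bS_{\hat\mu}R\cong(\bS_\mu R)^*$, which does not depend on $\beta$, takes $\im(\xi\beta)_\lambda$ to the image of
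\[
\bS_{\mu'}K^*\longrightarrow\bS_{\mu'}W\overset{B_\mu}{\longrightarrow}(\bS_\mu R)^* .
\]
This is contained in the image of $B_\mu$ for every $\beta$, and it equals that image for the large presentation we started with. So $\rank\xi_\lambda=\rank B_\mu$, which proves Theorem~\ref{quiver}. \qed

\section{A Tableau Formula in Type A}

Let $Q$ be a path with vertices $1,\ldots,n$ in order, and with any orientation. Fix a presentation of $R$, not necessarily large. Set
\[
\kappa_c=k_1+\cdots+k_c,\qquad \nu_c=l_{c+1}+\cdots+l_n,\qquad k=\kappa_n,\qquad l=\nu_0,
\]
and $z_i=l-\dim P(N)_i$. For $0\leq c\leq n$, call $c$ \textit{leftward} if there is an arrow $c\leftarrow c+1$, and \textit{rightward} otherwise, and set
\[
(p_c,q_c)=\begin{cases}(\kappa_c,\;\nu_c)&\text{if $c$ is rightward,}\\(k+\nu_c,\;l+\kappa_c)&\text{if $c$ is leftward.}\end{cases}
\]
For $0\leq a,b\leq n$, set
\[
\rho_{ab}=l_{a+1}+\cdots+l_b-\dim\Hom_Q(R,I[a+1,b])
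\]
if $a<b$, and $\rho_{ab}=0$ otherwise. For a permutation $w$, write $r_w(p,q)=\#\{j\leq p\mid w(j)\leq q\}$. Let $w_*=l+1\;\cdots\;l+k\;\;1\;\cdots\;l$. Define $v$ to be the permutation of minimal length such that
\begin{equation}\label{ranks}
r_v(p_b,q_a)=r_{w_*}(p_b,q_a)+\rho_{ab}\qquad\text{for all $a$ and $b$.}
\end{equation}
(The proof will show that it exists and is unique.) A \emph{tableau} here increases strictly along rows and down columns. Its word is read from the top row to the bottom, each row from right to left.

\begin{thm}\label{tableau}
Suppose each $\mu(i)$ lies in the rectangle with $e_i$ rows and $k_i$ columns. Then $c_\mu(R)$ is the number of sequences $(T_1,\ldots,T_n)$ of tableaux such that
\begin{enumerate}
\item $T_i$ has shape $\mu(i)'+(z_i^{\,k_i})$;
\item the entries of $T_i$ lie strictly between $\kappa_{i-1}$ and $\kappa_i+l$;
\item the words of $T_1,\ldots,T_n$, in this order, form a reduced word for $v$.
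\end{enumerate}
\end{thm}

By Theorem~\ref{quiver}, this accounts for all the coefficients once $k_i\geq\dim W_i$. In example \eqref{example}, take $(k_i)=(1,2,1,1)$ and $(l_i)=(2,1,3,0)$. Then $(z_i)=(4,0,3,3)$ and $v=5\;1\;2\;3\;7\;6\;10\;11\;4\;8\;9$. With rows separated by a slash, the four sequences are
\[
\begin{array}{l|l|l|l}
T_1&T_2&T_3&T_4\\ \hline
1\;2\;3\;4&5\;6\,/\,6&7\;8\;9&8\;9\;10\\
1\;2\;3\;4\;6&5\,/\,6&7\;8\;9&8\;9\;10\\
1\;2\;3\;4&5\,/\,6&5\;7\;8\;9&8\;9\;10\\
1\;2\;3\;4&5\,/\,6&7\;8\;9&5\;8\;9\;10
\end{array}
\]

The proof uses the block matrix of Kinser and Rajchgot \cite{KR}, applied to a presentation instead of to the representation itself. The last step is a splitting argument of the kind used in \cite{BKTY}.

\begin{proof}
Let $\cN\subset\Hom(K,P(N))$ be the closure of the set of presentations of $R$. The bundle $\Hom(K,\cS)$ over $Z$ maps birationally onto $\cN$. By Lemma~\ref{integral}, the $\prod GL(K_i)$-equivariant class of $\cN$ is
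\[
\int_Zc_{\text{top}}(\Hom(K,\cE))=\sum_\mu c_\mu(R)\,s_{\mu'}(K^*).
\]
Regard a map $P(K)\to P(N)$ as a $k\times l$ matrix $X$, with row blocks $K_1,\ldots,K_n$ and column blocks $N_n,\ldots,N_1$. The block $(K_i,N_j)$ is required to vanish unless there is a path from $j$ to $i$, which is $z_i$ conditions on each row of block $i$. So in the space of all $k\times l$ matrices,
\begin{equation}\label{class}
[\cN]=\sum_\mu c_\mu(R)\prod_is_{\mu(i)'+(z_i^{k_i})}(K_i^*).
\end{equation}

For any $k\times l$ matrix $X$, let $r_X(p,q)$ be the rank of the upper left $p\times q$ corner of
\[
\Phi(X)=\begin{pmatrix}X&I_k\\I_l&0\end{pmatrix}.
\]
Row and column operations show that $r_X(p_b,q_a)-r_{w_*}(p_b,q_a)$ is the rank of the submatrix of $X$ obtained as follows. Delete the blocks of index greater than $b$ from the rows if $b$ is rightward, and from the columns if $b$ is leftward. Delete the blocks of index at most $a$ from the columns if $a$ is rightward, and from the rows if $a$ is leftward.

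The submatrices with $a=b$ all vanish exactly when $X$ is a map $P(K)\to P(N)$. In that case, for any $a$ and $b$, the submatrix has the same rank as the one whose row and column blocks both run over $a+1,\ldots,b$. For $a<b$, the latter is the matrix of $\Hom_Q(X,I[a+1,b])$, whose kernel is $\Hom_Q(\operatorname{Coker}X,I[a+1,b])$. A representation is determined by the dimensions of its spaces of maps to the indecomposables \cite{ARS}, and a map with cokernel $R$ is injective, by dimension. Therefore $r_X$ satisfies the equations \eqref{ranks} exactly when $X$ is a presentation of $R$.

The invertible matrices with these corner ranks form a double coset for two parabolic subgroups. So the permutations satisfying \eqref{ranks} form a double coset, with a unique minimal element $v$. The descents of $v$ are among the $p_b$, and those of $v^{-1}$ are among the $q_a$. The double coset of matrices is open in the set defined by $r\leq r_v$. So the presentations of $R$ are open in the irreducible Kazhdan-Lusztig variety $\{X\mid r_X\leq r_v\}$, which must then be $\cN$. Let $x_1,\ldots,x_k$ be the weights of the rows. The formula of \cite{AJS} and \cite{Bi} for the class of this variety (cf.~\cite{WY}) is
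\[
[\cN]=\sum x_1^{|\mathbf a_1|}\cdots x_k^{|\mathbf a_k|},
\]
the sum over all reduced words $\mathbf a_1\cdots\mathbf a_k$ for $v$ in which each $\mathbf a_r$ is strictly decreasing, with letters $s$ satisfying $r\leq s<r+l$.

For $\kappa_{i-1}<r\leq\kappa_i$, these bounds can be relaxed to $\kappa_{i-1}<s<\kappa_i+l$ without changing the sum. Indeed, suppose a word with the relaxed bounds has a letter $s<r$ in some $\mathbf a_r$, and take the last such letter. All later letters are at least $s+2$, so $s$ is a descent of $v$. But $\kappa_{i-1}<s<\kappa_i$, so $s$ is not one of the $p_b$. Similarly, the first letter $s\geq r+l$ would be preceded only by letters at most $s-2$, and would be a descent of $v^{-1}$. But $l+\kappa_{i-1}<s<l+\kappa_i$, so $s$ is not one of the $q_a$.

With the relaxed bounds, $[\cN]$ is the sum of the products $\prod F_{u_i}(K_i^*)$ of Stanley symmetric polynomials, over reduced factorizations $v=u_1\cdots u_n$ in which the letters of $u_i$ lie strictly between $\kappa_{i-1}$ and $\kappa_i+l$. The coefficient of $s_\sigma$ in $F_u$ is the number of tableaux of shape $\sigma$ whose word is a reduced word for $u$ (\cite{EG}, \cite{FG}). Comparing with \eqref{class} proves the theorem.
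\end{proof}

\section{Other Orbit Closures}

\subsection{Torus orbits}

Let $\cB$ be the algebra of diagonal matrices acting on $\C^N$, and let $S$ be any subspace. Then $Y$ is a torus orbit closure, so it has finitely many orbits. Its class depends only on the matroid of $S$ \cite{Sp}. Let $\phi_j\colon S\to\C^N/S$ be the map induced by projection to the $j^{\text{th}}$ coordinate axis. When the matroid is connected, $Y$ has dimension $N-1$, and the only relation among these maps is $\sum\phi_j=0$.

\begin{cor}
If the matroid of $S$ is connected, and $|\lambda|=N-1$, then $\int_Ys_\lambda(\cS^*)$ is the rank of $(\phi_1\wedge\cdots\wedge\phi_{N-1})_\lambda$. In particular, these ranks depend only on the matroid.
\end{cor}

\subsection{Diagram varieties}

Let $M=S\oplus S'$, with bases $e_a$ of $S$ and $f_b$ of $(S')^*$, and let $D$ be any set of pairs $(a,b)$. Let $\mathcal J\subset\Hom(S,S')$ be the space of matrices vanishing on $D$. The \emph{diagram variety} $Y_D$ is the closure of the set of graphs of elements of $\mathcal J$. The \emph{Schur module} of $D$ is the $GL(S)$-module generated by the wedge product of the $e_a\otimes f_b$, for $(a,b)\in D$.

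The variety $Y_D$ is the orbit closure of $S$ for the algebra $\C\oplus\mathcal J\subset\End(M)$, and its tangent space at $S$ is $\mathcal J$. The inequality in Theorem~\ref{main}, with Lemmas~\ref{span} and \ref{dual}, gives

\begin{cor}
For every diagram $D$, the coefficient of the Schubert class $s_\lambda(\cS^*)$ in $[Y_D]$ is at most the multiplicity of $\bS_\lambda S$ in the Schur module of $D$.
\end{cor}

Liu \cite{L} conjectured that these numbers are equal. Pawlowski \cite{P1} proved the inequality for diagrams of permutations, and found a diagram for which it is strict. His example shows that the equality in Theorem~\ref{main} requires some hypothesis on the boundary.

\end{document}
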